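# SYZYGIES OF PLURICANONICAL EMBEDDINGS AND THE CANONICAL RING OF SURFACES

Claude

*Autonomous unpublished manuscript*

## Introduction.

Ciliberto [C] bounded the degrees of the generators of the canonical ring of a surface of general type. Mendes Lopes [ML] lowered the bound to 4 for surfaces with $p_g=0$ and $K^2\geq5$. For curves, such questions are answered by the theorems of Noether and Petri, which Green [G] placed in the sequence of properties $N_p$. For surfaces, Reider's theorem [R] says that an adjoint bundle of large degree is very ample unless some curve has small degree. This paper proves theorems of the same kind for equations and syzygies.

If $H$ is ample and $m\geq p+3$, then $K+mH$ satisfies $N_p$ when $H$ is very ample (Ein–Lazarsfeld [EL]) or base point free (Bangere–Lacini [BL]). When $K$ or $H$ is merely ample, these theorems require a multiple of $K$ that grows with $p$. Mukai's conjecture, that $K+(p+4)H$ satisfies $N_p$ for every ample $H$, has just been disproved by Caucci and Park [CP]. Criteria of Reider type for $N_p$ were known for surfaces with numerically trivial canonical class ([KL], [AKL]).

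We first give a numerical criterion for $N_p$ on an arbitrary surface, in which the multiple of $K$ does not depend on $p$ (theorem (3.1)). It has the following consequences ((3.3), (3.4)).

* *On every surface and for every ample $H$, the bundle $4K+mH$ satisfies $N_p$ for $m\geq 3p+16$.*
* *If $K$ is ample, $K^2>81(p+4)$ and $K\cdot C>9(p+4)$ for all curves $C$, then the 4-canonical embedding satisfies $N_p$.* Both bounds have to grow linearly with $p$.

For $p\leq3$, the multiples $4K$ in these two statements can be lowered to $2K$ and $3K$ respectively (theorem (3.2)). We then prove an analogue of the theorems of Noether and Petri for the bicanonical map ((4.1), (4.4)).

* *There is an absolute constant $c$ such that, if $K^2\geq c$ and $K\cdot C\geq c$ for all curves $C$, then the bicanonical embedding is projectively normal, is cut out by quadrics and satisfies $N_3$. The canonical ring is then generated in degree $\leq3$, with relations in degree $\leq6$.*

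No assumption is made on $|K|$ or on the irregularity. For regular surfaces, generation in degree $\leq 3$ was known under much weaker hypotheses ([C], [Ko], [F]).

Following Voisin [V], we compute syzygies on Hilbert schemes. The positivity comes from the nef divisors of Bayer–Macrì [BM], in the form found by Bertram, Fleck, Pan and Sullivan [BFPS]. Kawamata–Viehweg vanishing has been used on these spaces before (see [Sc], [ChP]), but for many points the natural boundary is not log canonical [Sc]. We avoid that boundary by doubling one of the points (lemma (2.3)). The bicanonical bundle lies just beyond the reach of the nef divisors. We reach it with an auxiliary linear system, whose multiplier ideal reduces the problem to curves.

## Notation and conventions.

$S$ is a smooth complex projective surface and $K$ is its canonical divisor. A *curve* is a nonzero effective divisor. Line bundles are written additively, and $\equiv$ denotes numerical equivalence.

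For $L$ very ample, $M_L$ is the kernel of $H^0(L)\otimes\mathcal O_S\to L$. The bundle $L$ *satisfies $N_p$* if it is normally generated and, for $1\le i\leq p$, the $i$-th module in the minimal resolution of its homogeneous coordinate ring is generated in degree $i+1$.

We write $S^{(n)}$ for the symmetric product and $S^{[n]}$ for the Hilbert scheme. A $\mathbf Q$-divisor $D$ on $S$ induces a symmetrized divisor $D_n$ on $S^{[n]}$. We denote by $\partial_n$ the divisor of non-reduced schemes, and set $\delta_n=-\det\mathcal O^{[n]}$, so that $2\delta_n\equiv\partial_n$. The log discrepancy of a divisorial valuation $v$ over $X$ is $a_X(v)$.

An ample $\mathbf Q$-divisor $A$ *satisfies $(R_n)$* if
$$A^2\geq 9n\qquad\text{and}\qquad A\cdot C\geq\min(3n,\ C^2+2n)\quad\text{for every curve }C.$$
This implies $(R_{n'})$ for all $n'\leq n$.

## 1. Auxiliary results.

**(1.1)** ([G], [EL]) *Let $L$ be very ample and $B$ any line bundle. The Koszul group $K_{i,q}(B;L)$, which is the degree $i+q$ part of $\mathrm{Tor}_i$ of the $\mathrm{Sym}\,H^0(L)$-module $\bigoplus_j H^0(B+jL)$, injects into $H^1(\wedge^{i+1}M_L\otimes(B+(q-1)L))$. In particular, $L$ satisfies $N_p$ if $H^1(\wedge^kM_L\otimes jL)=0$ for $1\leq k\leq p+1$ and $j\geq1$.*

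**(1.2)** (Reider [R], Beltrametti–Sommese [BS]) *Let $B$ be a nef line bundle. If $B^2\geq10$, then $K+B$ is very ample unless some curve has $B\cdot C\leq2$ and $C^2\geq-2$. If $B^2\geq4s+5$ and $B\cdot C\geq2s+2$ for all curves, then $K+B$ separates all subschemes of length $s+1$.*

**(1.3)** (see [EGL], [Le]) *$S^{[n]}$ is a crepant resolution of $S^{(n)}$. One has $\det L^{[n]}=L_n-\delta_n$. The sections of this bundle are the alternating sections $\wedge^nH^0(L)$ of $L^{\boxtimes n}$.*

*Let $N$ parametrize pairs $\xi\subset\xi'$ of lengths $k$ and $k+1$. Let $\tau$, $\rho$, $x$ send a pair to $\xi$, to $\xi'$ and to the residual point. Then $N$ is smooth, and $(x,\tau):N\to S\times S^{[k]}$ is the blow-up of the universal subscheme $\Xi$. The exceptional divisor $E$ is irreducible and is the ramification divisor of the generically finite map $\rho$. Moreover*
$$K_N=x^*K+\tau^*K_k+E,\qquad \rho^*D_{k+1}=x^*D+\tau^*D_k,\qquad\rho^*\partial_{k+1}=\tau^*\partial_k+2E .$$

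**(1.4)** (Scala [Sc], main theorem and §2.4) *The pair $(S^{[n]},\frac12\partial_n)$ is klt for $n\leq5$. It is not log canonical for $n\geq9$.*

**(1.5)** ([AB], [Ma]; see [BHL], §2) *Let $A$ be an ample $\mathbf Q$-divisor, and put $\mu=A\cdot c_1/(A^2\,\mathrm{rk})$ and $\mathrm{ch}^s=e^{-sA}\mathrm{ch}$. For $t>0$ there is a stability condition $\sigma_{s,t}$ with central charge*
$$\zeta=-\mathrm{ch}_2^s+\tfrac12t^2A^2\,\mathrm{ch}_0+i\,A\cdot\mathrm{ch}_1^s .$$
*Its heart consists of the two-term complexes with $\mu_{\max}(\mathcal H^{-1})\leq s<\mu_{\min}(\mathcal H^0)$.*

*For $\xi\in S^{[n]}$ and $s<0$, the ideal $I_\xi$ is stable when $t\gg0$. Its walls are nested semicircles with centre $(-b,0)$ and radius $r$, where $r^2=b^2-2n/A^2$. At the top of each, $\mathrm{Re}\,\zeta(I_\xi)=0$. A destabilizing sequence at one point of a wall is a destabilizing sequence along the whole wall.*

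**(1.6)** (Bayer–Macrì [BM], lemma 3.3) *Let $\mathcal I$ be a family of $\sigma_{s,t}$-semistable objects of class $\mathbf v$ over a smooth projective curve $T$, and let $q:S\times T\to S$ be the projection. Then $\mathrm{Im}\big(-\zeta(Rq_*\mathcal I)/\zeta(\mathbf v)\big)\geq0$.*

**(1.7)** (see [L], chapter 9) *Let $X$ be smooth and projective, $\Delta$ an effective $\mathbf Q$-divisor, $\mathfrak d$ the base ideal of a linear subsystem of $|D|$, and $\kappa\ge0$. The multiplier ideal $\mathcal J=\mathcal J(\Delta,\mathfrak d^\kappa)$ consists of the functions $g$ such that $v(g)+a_X(v)>v(\Delta)+\kappa v(\mathfrak d)$ for all divisorial $v$. If $\mathcal L-K_X-\Delta-\kappa D$ is nef and big, then $H^1(\mathcal L\otimes\mathcal J)=0$.*

*For every point $z$ of the centre of $v$, and every $g$ regular at $z$, one has $v(g)\leq\mathrm{mult}_z(g)\,a_X(v)$.*

## 2. Divisors on Hilbert schemes.

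For integral $A$, the next statement is essentially theorem 7.2 of [BFPS]. We need it for rational $A$, so we include a proof, which follows [BHL].

**(2.1) Proposition.** *If $A$ satisfies $(R_n)$ and $F=\frac12(K+A)$, then $F_n-\delta_n$ is nef on $S^{[n]}$.*

*Proof.* The semicircle of (1.5) with $b=\frac12$ has radius at least $\frac16$. Let $\sigma$ be its top point. We claim that every $I_\xi$ is $\sigma$-semistable.

If not, a subobject $\mathcal A$ destabilizes $I_\xi$ along a wall with $b>\frac12$ and $r>\frac16$. Then $\mathcal A$ is a torsion free sheaf with $\mu(\mathcal A)\geq r-b$. The kernel $\mathcal K$ of the nonzero map $\mathcal A\to I_\xi$ is either zero or has $\mu(\mathcal K)\leq-b-r$.

Suppose $\mathcal A$ has rank $h\geq2$. From $A\cdot c_1(\mathcal A)\leq A\cdot c_1(\mathcal K)$ we get $(2h-1)r\leq b$. Hence $\frac89b^2\leq b^2-r^2=2n/A^2\leq\frac29$, which contradicts $b>\frac12$.

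So $\mathcal A=I_\eta(-C)$ with $C\geq0$. At the top of the wall $\mathrm{Re}\,\zeta(\mathcal A)=\mathrm{Re}\,\zeta(I_\xi)$, that is,
$$b\,A\cdot C=\tfrac12C^2+n-\mathrm{length}(\eta).$$
Since $\mathcal A\neq I_\xi$, this gives $C\neq0$ and $A\cdot C<C^2+2n$. Also $A\cdot C\leq(b-r)A^2=2n/(b+r)<3n$. This contradicts $(R_n)$ and proves the claim.

Now let $T\to S^{[n]}$ be a map from a smooth curve. Let $\Gamma\subset S\times T$ be the corresponding family and $\Gamma_S=q_*[\Gamma]$. One has $\chi(\mathcal O_\Gamma)=n\chi(\mathcal O_T)-\delta_n\cdot T$. By Riemann–Roch,
$$\mathrm{ch}(Rq_*I_\Gamma)=\chi(\mathcal O_T)\,\mathrm{ch}(I_\xi)+\big(0,\ -\Gamma_S,\ \delta_n\cdot T-\tfrac12K\cdot\Gamma_S\big).$$
At $\sigma$ the number $\zeta(I_\xi)$ is a positive multiple of $i$, and $\mathrm{Re}\,\zeta(Rq_*I_\Gamma)=(F_n-\delta_n)\cdot T$. This is non-negative by (1.6). ◇

From now on $f:Y\to S$ is either the identity or the normalization of an irreducible curve. Put $N_Y=Y\times_SN$, and keep the names $x,\tau,\rho,E$ for the induced maps and divisor. Put $\Delta=\frac12\tau^*\partial_k$.

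Translating the points that lie near the residual point shows that $x:N\to S$ is, locally analytically on $N$, the projection of a product. In this product $E$ and $\Delta$ are pulled back from the fibre. So $N_Y$ is smooth and birational to $Y\times S^{[k]}$, the divisor $E$ is reduced on it, and $K_{N_Y}=x^*K_Y+\tau^*K_k+E$.

**(2.2) Lemma.** *Let $L$ be very ample on $S$, let $D$ be a line bundle on $Y$, and put*
$$\mathcal L=x^*D+\tau^*(L_k-\delta_k)-E .$$
*Then $x_*\mathcal L=f^*\!\wedge^k\!M_L\otimes D$. If $H^1(\mathcal L\otimes\mathcal J)=0$ for an ideal $\mathcal J$, then $H^1(Y,x_*(\mathcal L\otimes\mathcal J))=0$.*

*Proof.* By (1.3), $x_*\tau^*(L_k-\delta_k)=\wedge^kH^0(L)\otimes\mathcal O_Y$. A local section $\varphi(y;z_1,\dots,z_k)$ of this sheaf vanishes on $E$ exactly when it vanishes for $z_1=f(y)$. This says that $\varphi$ lies in the kernel of the contraction to $\wedge^{k-1}H^0(L)\otimes f^*L$, and that kernel is $f^*\wedge^kM_L$. The last assertion follows from the Leray spectral sequence. ◇

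The following lemma is the key to section 3.

**(2.3) Lemma.** *Let $F$ be a $\mathbf Q$-divisor on $S$ such that $F_{k+3}-\delta_{k+3}$ is nef. There is an ideal $\mathfrak c\subset\mathcal O_N$ with trivial multiplier ideal, and a log resolution $\pi:N'\to N$ with $\mathfrak c\,\mathcal O_{N'}=\mathcal O(-G)$, such that*
$$P=\pi^*\big(x^*(3F+K)+\tau^*(F_k-\delta_k)-2E\big)-G$$
*is nef.*

*Proof.* On $S\times S^{[k]}$, consider the sheaf whose fibre at $(x,\xi)$ is $\mathcal O_S/(I_\xi+\mathfrak m_x^2)$. Let $\mathfrak w$ be its zeroth Fitting ideal. We claim that $\mathfrak w\,\mathcal O_N=\mathfrak c(-2E)$, where $\mathfrak c$ has log canonical threshold at least 3.

*Reduction to generic matrices.* Work near a point $(x_0,\xi_0)\in\Xi$, with coordinates $s=(s_1,s_2)$ at $x_0$. By the Hilbert–Burch theorem, $I_\Xi$ is generated by the maximal minors of an $(r+1)\times r$ matrix $\Phi(s,\xi)$.

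Let $\Psi(s)$ be a small matrix of polynomials of degree $\leq1$. The minors of $\Phi+\Psi$ define a flat deformation of the part of $\xi$ near $x_0$. Keeping the rest of $\xi$ fixed, we get a holomorphic map $(\xi,\Psi)\mapsto\xi_\Psi\in S^{[k]}$. It is the identity for $\Psi=0$, so it is a submersion.

After pulling back by this map, $I_\Xi$ and $\mathfrak w$ are given by universal formulas in the 1-jet $(\Phi_0,\Phi_1,\Phi_2)$ of $\Phi+\Psi$ at $s=x$. The map sending $(x,\xi,\Psi)$ to this jet is also a submersion. So to prove the claim we may take $\Phi_0,\Phi_1,\Phi_2$ to be generic matrices.

*The computation.* The blow-up of the maximal minors of $\Phi_0$ is $\{(\Phi_0,\ell):\ell\in\mathbf P^r,\ \ell\Phi_0=0\}$. On a standard chart, make a row operation depending only on $\ell$, and centre $s$ at $x$. Modulo $\mathfrak m_x^2$ the matrix becomes
$$\begin{pmatrix}\Lambda+O(s)\\ s_1b_1+s_2b_2\end{pmatrix}.$$
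The entries of the $r\times r$ matrix $\Lambda$ and of the rows $b_1,b_2$ are part of a coordinate system. The divisor $E$ has equation $e=\det\Lambda$.

Up to sign, the maximal minors are $e+O(s)$ and the entries of $(s_1b_1+s_2b_2)\,\mathrm{adj}\,\Lambda$. Let $b$ be the matrix with rows $b_1,b_2$. Presenting $\mathcal O_S/(I_\xi+\mathfrak m_x^2)$ on the generators $1,s_1,s_2$, we find
$$\mathfrak w\,\mathcal O_N=e\cdot I_2\big(\,e\,\mathrm{Id}_2\ \big|\ b\,\mathrm{adj}\,\Lambda\,\big),$$
where $I_2$ denotes the ideal of $2\times2$ minors.

Consider the generic $(r+2)\times r$ matrix $\binom{\Lambda}{b}$. By Cramer's rule, the entries of $b\,\mathrm{adj}\,\Lambda$ are its maximal minors that use one row of $b$. By Sylvester's identity, the $2\times2$ minors of $b\,\mathrm{adj}\,\Lambda$ are $e$ times its maximal minors that use both rows of $b$. Hence $\mathfrak w\,\mathcal O_N=e^2\mathfrak c$, where $\mathfrak c$ is the ideal of maximal minors of $\binom{\Lambda}{b}$.

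Blowing up the zero matrix gives a divisor of log discrepancy $r(r+2)$, along which $\mathfrak c$ has order $r$. On each chart the residual ideal is that of a generic $(r+1)\times(r-1)$ matrix, in variables independent of the exceptional equation. By induction the threshold of $\mathfrak c$ is $\min_{j\geq1}(j+2)=3$. This proves the claim.

*Nefness.* Choose $\pi$ so that $(x,\xi)\mapsto\xi\cup V(\mathfrak m_x^2)$ extends to a morphism $\varphi:N'\to S^{[k+3]}$. There is a natural map of bundles of rank $k+3$ on $N'$,
$$\varphi^*\mathcal O^{[k+3]}\longrightarrow\mathcal O_\xi\oplus\mathcal O_S/\mathfrak m_x^2 .$$
Its cokernel is $\mathcal O_S/(I_\xi+\mathfrak m_x^2)$, so its determinant vanishes on $2\pi^*E+G$. The bundle $\mathcal O_S/\mathfrak m_x^2$ has determinant $x^*K$. Therefore $P\equiv\varphi^*(F_{k+3}-\delta_{k+3})$. ◇

**(2.4) Lemma.** *There is an absolute rational constant $\theta\in(0,1)$ with the following property. For $k\leq4$, and for every divisorial valuation $v$ over $N_Y$, extended to the function field of $Y\times S^k$,*
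$$a_{N_Y}(v)-v(\Delta)>\theta\,a_{Y\times S^k}(v).$$
*In particular $(N,\Delta)$ is klt.*

*Proof.* By (1.3), $K_N+\Delta$ is the crepant pull-back of $K_{S^{[k+1]}}+\frac12\partial_{k+1}$. So $(N,\Delta)$ is klt by (1.4).

For $S=\mathbf P^2$, choose $\theta>0$ such that $\big(N,(\Delta+\theta E)/(1-\theta)\big)$ is klt for all $k\le 4$. This condition is local analytic, so it holds for every $S$. By the product structure it holds on $N_Y$ too. It says that
$$a_{N_Y}(v)-v(\Delta)>\theta\big(a_{N_Y}(v)+v(E)\big)=\theta\,a_{Y\times S^{[k]}}(v).$$
Finally $a_{Y\times S^{[k]}}(v)=a_{Y\times S^k}(v)$, because $S^{[k]}\to S^{(k)}$ is crepant and $S^k\to S^{(k)}$ is étale in codimension 1. ◇

## 3. Syzygies on an arbitrary surface.

**(3.1) Theorem.** *Let $p\geq0$ and let $A$ satisfy $(R_{p+4})$. If $L$ is a line bundle such that $L-\frac12(7K+3A)$ is nef and big, then $L$ is very ample and satisfies $N_p$.*

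*Proof.* A $K$-negative extremal ray is spanned by a $(-1)$-curve, a fibre of a ruling, or a line in $\mathbf P^2$. By $(R_4)$, these curves have $A$-degree at least $7$, $8$ and $9$ respectively. So $3K+A$ is nef by the cone theorem, and hence so is $2K+A$.

It follows that $B=L-K$ is the sum of $\frac23A$ and a nef divisor, so $B^2\geq16$. A curve with $B\cdot C\leq2$ and $C^2\geq-2$ would have $A\cdot C\leq3$, whereas $(R_4)$ gives $A\cdot C\geq6$. So $L$ is very ample by (1.2).

Put $F=\frac12(K+A)$, and fix $1\leq k\leq p+1$ and $j\geq1$. By (2.1), lemma (2.3) applies. Take $Y=S$ and $D=jL$ in (2.2). Then
$$\pi^*(\mathcal L-K_N)-G\equiv P+\pi^*\big(x^*(jL-2K-3F)+\tau^*(L-K-F)_k\big).$$
The two divisors
$$jL-2K-3F=jL-\tfrac12(7K+3A),\qquad L-K-F=\big(L-\tfrac12(7K+3A)\big)+(2K+A)$$
are nef and big. So $\pi^*(\mathcal L-K_N)-G$ is nef and big.

The multiplier ideal of $\mathfrak c$ is trivial, so Kawamata–Viehweg vanishing on $N'$ gives $H^1(N,\mathcal L)=0$. By (2.2), $H^1(\wedge^kM_L\otimes jL)=0$, and (1.1) concludes the proof. ◇

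**(3.2) Theorem.** *Let $p\leq3$ and let $A$ satisfy $(R_{p+2})$. If $L$ is very ample and $L-2K-A$ is nef and big, then $L$ satisfies $N_p$.*

*Proof.* With $F$, $k$, $j$ and $\mathcal L$ as in the previous proof,
$$\mathcal L-K_N-\Delta\equiv2\rho^*(F_{k+1}-\delta_{k+1})+x^*(jL-2K-A)+\tau^*(L-2K-A)_k .$$
This is nef and big by (2.1), and $(N,\Delta)$ is klt by (2.4). So $H^1(N,\mathcal L)=0$, and we conclude as before. ◇

**(3.3) Corollary.** *Let $H$ be an ample divisor on any surface $S$.*

*i) $4K+mH$ satisfies $N_p$ for $m\geq3p+16$.*

*ii) If $p\leq3$, then $2K+mH$ satisfies $N_p$ for $m\geq2p+7$.*

*Proof.* The divisor $(2n+1)H$ satisfies $(R_n)$. Indeed, a curve on which it has degree less than $3n$ has $H\cdot C=1$, and then $C^2\leq1$ by the index theorem. Recall also that $K+3H$ is nef.

For i), apply (3.1) with $A=(2p+9)H$. For ii), the bundle is very ample by (1.2), and we apply (3.2) with $A=(2p+5)H$. ◇

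**(3.4) Corollary.** *Let $K$ be ample.*

*i) If $K^2>81(p+4)$ and $K\cdot C>9(p+4)$ for all curves $C$, then $mK$ satisfies $N_p$ for every $m\geq4$.*

*ii) If $p\leq3$, $K^2>9(p+2)$ and $K\cdot C>3(p+2)$ for all curves $C$, then $3K$ satisfies $N_p$.*

*Proof.* Take $A=\alpha K$. For i), use (3.1) with $\alpha$ slightly smaller than $\frac13$. For ii), use (1.2) and (3.2) with $\alpha$ slightly smaller than $1$. ◇

**(3.5) Observations.**

1. Both hypotheses of (3.4), i) are necessary, up to the constants. By Green's $K_{p,1}$ theorem [G], $N_p$ for $4K$ forces $p<h^0(4K)-3\leq7K^2$.

   For the curves, let $S=C\times C'$, where $C$ has genus $g\ge2$ and $C'$ has arbitrarily large genus. A general divisor of $|3K_C|$ on a fibre $C$ spans a $\mathbf P^{6g-8}$ that meets the 4-canonical image in exactly $6g-6$ points. So $N_p$ fails for $p\geq3K\cdot C-2$, by [EGHP], theorem 1.1.

2. For $p=0$ the bound $m\geq7$ in (3.3), ii) cannot be lowered, as $\mathbf P^2$ shows.

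## 4. The bicanonical embedding and the canonical ring.

Put $\nu=4000$, $\lambda_0=\theta/(4\nu)$ and $c=45/\lambda_0^4$.

**(4.1) Theorem.** *Suppose that $K^2\geq c$ and $K\cdot C\geq c$ for every curve $C$. Then*
$$H^1(\wedge^kM_{2K}\otimes jK)=0\qquad\text{for }1\leq k\leq4,\ j\geq2 .$$
*In particular the bicanonical embedding satisfies $N_3$.*

We keep these hypotheses throughout the section. They imply that $K$ is ample and that $\lambda_0K$ and $\lambda_0^2K$ satisfy $(R_5)$. By (1.2), they also imply that $2K$ is very ample and generates $\nu$-jets at every point. We write $K$ also for $f^*K$ on $Y$.

For an integer $l\gg0$, put $V=H^0(S,2lK)$ and $W=H^0(Y,2lK)$. Let $U\subset W\otimes V$ be the space of sections on $Y\times S$ that vanish to order at least $32l$ along the graph of $f$.

**(4.2) Lemma.** *There are an effective divisor $Z_0$ on $Y$ and a finite set $\Sigma\subset Y$ with the following properties.*

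*a) If $Y=S$, then $K\cdot Z_0\leq lK^2$.*

*b) Let $y\notin\Sigma$, let $u$ be an equation of $Z_0$ at $y$, and let $z_1,\dots,z_k\in S$. There is an $\mathcal O_{Y,y}$-linear combination $\sigma$ of elements of $U$ that is divisible by $u$, and such that $\sigma/u$ has multiplicity less than $\nu l$ at every $(y,z_i)$.*

*Proof.* Since $2K$ is very ample, $T_S\otimes5K=\Omega_S\otimes4K$ is globally generated. So $f^*\Omega_S$ embeds in $\mathcal O_Y(5K)^{\oplus2}$. Put $w=\dim W$ and $\gamma=4\cdot10^6$. For $l\gg0$,
$$\mathrm{codim}\,U\leq\sum_{i<32l}h^0(\mathrm{Sym}^if^*\Omega_S\otimes4lK)\leq528\,l^2\,h^0(Y,164lK)\leq\gamma l^2w .$$
Put $d=\nu l(\nu l+1)/2$, so that $d\geq2\gamma l^2$. Let $\mathcal U\subset V\otimes\mathcal O_Y$ be the image of $U\otimes\mathcal O_Y(-2lK)$, and let $\mathcal Q$ be the quotient.

The rank of $\mathcal Q$ is less than $d$. Otherwise there are $e_1,\dots,e_d\in V$ that are generically independent in $\mathcal Q$. Then $W\otimes\langle e_1,\dots,e_d\rangle$ meets $U$ trivially, so $\mathrm{codim}\,U\geq dw$, which is impossible.

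Let $C\subset Y$ be a prime divisor with local equation $u_C$. At its generic point write
$$\mathcal Q\cong\bigoplus_i\mathcal O/(u_C^{b_i}),\qquad\infty\geq b_1\geq b_2\geq\dots\geq0,$$
where $b_i=\infty$ denotes a free summand. Put $b_C=b_d$. This is finite, and it is zero for all but finitely many $C$. Define $Z_0=\sum b_CC$.

*Proof of a).* For general $e_1,\dots,e_d\in V$, the induced map $\mathcal O_{Z_0}^{\oplus d}\to\mathcal Q\otimes\mathcal O_{Z_0}$ is injective at all generic points of $Z_0$. Hence
$$U\cap\big(W\otimes\langle e_1,\dots,e_d\rangle\big)\subset H^0(2lK-Z_0)\otimes\langle e_1,\dots,e_d\rangle .$$
So $d\,\big(w-h^0(2lK-Z_0)\big)\leq\gamma l^2w$, and therefore $h^0(2lK-Z_0)\geq w/2$.

Suppose $Y=S$. Put $D=2lK-Z_0$ and take a smooth curve $H\in|2K|$. Restricting the divisors $D-iH$ to $H$ gives
$$h^0(D)\leq\sum_{i\geq0}\max\big(0,\,(D-iH)\cdot H+1\big)\leq\frac{(K\cdot D)^2}{2K^2}+O(l),$$
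where the implied constant depends only on $S$. Since $w/2=l^2K^2+O(l)$, we get $K\cdot D\geq lK^2$ for $l\gg0$. This proves a).

*Proof of b).* Let $\mathcal U'$ be the sheaf of sections $\sigma'$ of $V\otimes\mathcal O_Y$ such that $\mathcal O(-Z_0)\,\sigma'\subset\mathcal U$. At the generic point of a prime divisor $C$, the fibre of $(V\otimes\mathcal O_Y)/\mathcal U'$ has dimension $\#\{i:b_i>b_C\}<d$. By semicontinuity, its fibres have dimension less than $d$ outside a finite set $\Sigma$.

So for $y\notin\Sigma$ the image of $\mathcal U'_y$ in $V$ has codimension less than $d$. On the other hand $2lK$ generates $\nu l$-jets. Hence the sections of multiplicity at least $\nu l$ at a given point $z_i$ form a subspace of $V$ of codimension exactly $d$. It suffices to take $\sigma=u\sigma'$ with $\sigma'\in\mathcal U'_y$ general. ◇

**(4.3) Proposition.** *Let $1\leq k\leq4$ and $\lambda\in\{\lambda_0,\lambda_0^2\}$. Let $G$ be a line bundle on $Y$ such that $G-(1-\lambda)K$ is nef, and put*
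$$\mathcal E=f^*\!\wedge^k\!M_{2K}\otimes(K_Y+G).$$
*There are a subsheaf $\mathcal F\subset\mathcal E$ with $H^1(\mathcal F)=0$ and an effective divisor $Z$ on $Y$ such that $\mathcal F\supset\mathcal E(-Z)$ outside a finite set. If $Y=S$, then $K\cdot Z\leq(\lambda/\lambda_0)K^2$.*

*Proof.* For $\sigma\in U$ put $\sigma^\sharp=\prod_{i=1}^k\sigma(y,z_i)$. This descends to $Y\times S^{(k)}$, and on $N_Y$ it vanishes along $E$ to order at least $32l$. So the $\sigma^\sharp$ span a subsystem of $|D'|$, where
$$D'=2l\,(k\,x^*K+\tau^*K_k-16E).$$
Let $\mathfrak d$ be its base ideal, and put $\mathcal J=\mathcal J\big((1-16\lambda)\Delta,\ \mathfrak d^{\lambda/2l}\big)$.

Take $L=2K$ and $D=K_Y+G$ in (2.2). Put $F=\frac12(1+\lambda)K$ and $\kappa=(1-8\lambda)(1+\lambda)$, so that $\kappa<1-7\lambda$. By (1.3),
$$\begin{aligned}\mathcal L-K_{N_Y}-(1-16\lambda)\Delta-\tfrac{\lambda}{2l}D'\equiv{}&(2-16\lambda)\,\rho^*(F_{k+1}-\delta_{k+1})\\&+x^*\big(G-(k\lambda+\kappa)K\big)+(1-\lambda-\kappa)\,\tau^*K_k .\end{aligned}$$
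The first term is nef by (2.1). The sum of the other two is the pull-back of an ample class on $Y\times S^{(k)}$. By (1.7) and (2.2), the subsheaf $\mathcal F=x_*(\mathcal L\otimes\mathcal J)$ of $\mathcal E$ has $H^1(\mathcal F)=0$.

Put
$$Z=\Big\lfloor\frac{\lambda k}{\theta l}\,Z_0\Big\rfloor .$$
If $Y=S$, then $K\cdot Z\leq(4\lambda/\theta)K^2\leq(\lambda/\lambda_0)K^2$ by (4.2). Enlarge $\Sigma$ so that the support of $Z_0$ is smooth outside $\Sigma$. It remains to prove that $\mathcal J\supset x^*\mathcal O(-Z)$ over $Y\setminus\Sigma$.

Let $v$ be a divisorial valuation whose centre on $Y$ is not contained in $\Sigma$. Extend it to $Y\times S^k$ and write $a=a_{Y\times S^k}(v)$. Choose a point $(y,z_1,\dots,z_k)$ of its centre with $y\notin\Sigma$, and take $u$ and $\sigma$ as in (4.2), b).

By polarization, $\sigma^\sharp$ is an $\mathcal O_{Y,y}$-linear combination of the sections $\sigma_1^\sharp$ with $\sigma_1\in U$. The function $(\sigma/u)^\sharp$ has multiplicity less than $k\nu l$ at the chosen point. So by (1.7),
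$$v(\mathfrak d)\leq v(\sigma^\sharp)\leq k\,v(u)+k\nu l\,a .$$
Using (2.4) and $\lambda k\nu\leq\theta$, we obtain
$$a_{N_Y}(v)-(1-16\lambda)v(\Delta)-\frac{\lambda}{2l}v(\mathfrak d)\ >\ \frac\theta2\,a-\frac{\lambda k}{2l}\,v(u).$$

If $y\notin Z_0$, the right-hand side is positive. Otherwise $y$ is a smooth point of a unique component $C$ of $Z_0$, and then $a\geq v(u_C)$. With $\beta=\lambda kb_C/(\theta l)$, the right-hand side is at least
$$\tfrac\theta2(1-\beta)\,v(u_C)\ \geq\ -\lfloor\beta\rfloor\,v(u_C)\ =\ -v(x^*Z).$$
By (1.7), a local equation of $Z$ lies in $\mathcal J$. ◇

*Proof of theorem (4.1).* We apply (4.3) twice, first on curves and then on $S$. Write $M=\wedge^kM_{2K}$.

Let $C\subset S$ be an irreducible curve, and let $G$ be a line bundle on $C$ with $\deg G\geq(1-\lambda_0)K\cdot C$. Apply (4.3) with $\lambda=\lambda_0$ to the normalization $Y$ of $C$. The quotient $\mathcal E/\mathcal F$ has finite support, so $H^1(Y,\mathcal E)=0$. Since $f_*K_Y\subset\omega_C$ has finite colength, we get
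$$H^1(C,\ M\otimes\omega_C\otimes G)=0.\tag{$*$}$$

Now apply (4.3) with $Y=S$, $\lambda=\lambda_0^2$ and $G=(j-1)K$. We obtain $\mathcal F\subset\mathcal E=M\otimes jK$ and a divisor $Z$ with $K\cdot Z\leq\lambda_0K^2$. The group $H^1(\mathcal E)$ injects into $H^1(\mathcal E/\mathcal F)$. Modulo its subsheaf of finite length, $\mathcal E/\mathcal F$ is a quotient of $\mathcal E|_Z$. So it is enough to show that $H^1(\mathcal E|_{Z'})=0$ for all $0\leq Z'\leq Z$. We do this by induction on $Z'$.

If $Z'\neq0$, the index theorem gives
$$Z'^2\leq\frac{(K\cdot Z')^2}{K^2}\leq\lambda_0\,K\cdot Z' .$$
Hence some irreducible component $C$ of $Z'$ has $Z'\cdot C\leq\lambda_0K\cdot C$. Consider the exact sequence
$$0\to M\otimes\omega_C\otimes\big((j-1)K-Z'\big)\to\mathcal E|_{Z'}\to\mathcal E|_{Z'-C}\to0 .$$
The left-hand term has no $H^1$ by $(*)$, and the right-hand term has none by induction. This proves the vanishing, and $N_3$ follows from (1.1). ◇

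**(4.4) Corollary.** *Under the hypotheses of (4.1), the canonical ring $R=\bigoplus_jH^0(jK)$ is generated by its elements of degree $\leq3$. The ideal of relations is generated in degree $\leq6$.*

*Proof.* By (4.1) and (1.1), $K_{i,q}(\epsilon K;2K)=0$ for $i\leq3$, $q\geq2$ and $\epsilon\in\{0,1\}$. So, as a module over $\mathrm{Sym}\,R_2$, the ring $R$ is generated by $1$, $R_1$ and $R_3$, with relations in degree $\leq5$.

To present $R$ as an algebra, it suffices to add the relations that express the product of two of these generators as a linear combination of them. These relations have degree $\leq6$. ◇

**(4.5) Observations.**

1. Some hypothesis on curves is needed in (4.1), because a surface with a pencil of curves of genus 2 has non-birational bicanonical map. Our hypothesis also excludes $(-2)$-curves. The constant $c$ is certainly far from optimal, and (4.1) says nothing about surfaces with small $K^2$, such as those of [ML].

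2. We have not proved $N_p$ for the bicanonical embedding when $p\geq4$. The restriction $p\leq3$ in (3.2) and (4.1) comes only from (1.4). Scala conjectures that the pair in (1.4) is klt for $n\leq7$. This would extend both theorems to $p\leq5$, with a larger $c$. Since the pair is not log canonical for $n\geq9$, these proofs cannot cover all $p$.
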